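\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{them}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\tr}{tr}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\sE{{\mathsf E}}
\def\sF{{\mathsf F}}
\def\sH{{\mathsf H}}
\begin{document}

\title{Scalar Curvature, Anti-Canonical Divisors, and Symplectic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a compact symplectic $4$-manifold $(M,\omega)$ has a compatible metric of positive scalar curvature, a formula of Blair \cite{blair} shows that $c_1\cdot[\omega]>0$. We prove the converse, and show that the metric can even be taken to be K\"ahler. We then determine exactly which cohomology classes on a rational or ruled surface are self-dual for some Riemannian metric of positive scalar curvature. The main step holds in all dimensions: if a compact K\"ahler manifold has a non-empty smooth anti-canonical divisor, then each of its K\"ahler classes contains a metric of positive scalar curvature.
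\end{abstract}

A Riemannian metric $g$ on a symplectic manifold $(M,\omega)$ is {\em compatible} with $\omega$, or {\em almost-K\"ahler}, if $g=\omega(\cdot,J\cdot)$ for some almost-complex structure $J$. When $M$ is compact and $4$-dimensional, the scalar curvature $s$ of any such metric obeys Blair's formula \cite{blair}
\begin{equation}\label{blair}
\int_M\left(s+\tfrac12|\nabla\omega|^2\right)d\mu=4\pi\,c_1\cdot[\omega].
\end{equation}
A compatible metric with $s>0$ can therefore exist only if $c_1\cdot[\omega]>0$. Seiberg-Witten theory shows that this condition severely restricts the manifold \cite{liu,ohtaono}:

\begin{them}[Liu, Ohta-Ono]
A compact symplectic $4$-manifold which satisfies $c_1\cdot[\omega]>0$, or which carries any metric of positive scalar curvature, is diffeomorphic to a rational or ruled complex surface.
\end{them}

All rational and ruled surfaces do carry metrics with $s>0$, so the list of manifolds is known. It is a different matter to say which {\em symplectic forms} are compatible with such metrics. If $c_1>0$, Yau's theorem \cite{yau} provides a metric of positive Ricci curvature in every K\"ahler class. Beyond that, there are constructions which use symmetry, and gluing theorems for blow-ups with small exceptional divisors; see \cite{hitchin,lebruled,klp,rollinsinger,brown}, and \cite{shawang} for recent work on blow-ups. These leave out most classes on a surface which has been blown up many times. The difficulty is greatest near the wall $c_1\cdot[\omega]=0$, where \eqref{blair} forces any compatible metric with $s>0$ to be almost scalar-flat and almost K\"ahler in an integral sense. To our knowledge, it has remained open whether Blair's inequality is the only obstruction. We will show that it is.

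\begin{main}\label{sympl}
Let $(M,\omega)$ be a compact connected symplectic $4$-manifold. The following are equivalent:
\begin{enumerate}
\item[(i)] $c_1\cdot[\omega]>0$;
\item[(ii)] $\omega$ is compatible with a metric of positive scalar curvature;
\item[(iii)] $\omega$ is the K\"ahler form of a K\"ahler metric of positive scalar curvature, for some complex structure on $M$.
\end{enumerate}
\end{main}

This has consequences for metrics which are not assumed to have anything to do with symplectic geometry. A rational or ruled surface has $b_+=1$, so its intersection form is Lorentzian. We call a time-like class {\em future-pointing} if it lies in the same half-cone as the K\"ahler classes. The closed self-dual $2$-forms of a metric $g$ determine a time-like line in $H^2(M,\RR)$, the {\em period} of $g$, which only depends on the conformal class. Every time-like line is the period of some metric \cite{katz,scaduto}. For metrics with $s>0$, however, the Seiberg-Witten equations confine the period to one side of certain walls \cite{lebyam}. Our second result says that there is no further constraint.

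\begin{main}\label{period}
Let $M$ be the oriented $4$-manifold underlying a rational or ruled complex surface with first Chern class $c_1$. Let $\mathscr G$ be the group of orientation-preserving diffeomorphisms of $M$ which preserve the future cone. A future-pointing time-like class $\Omega$ spans the period of a Riemannian metric of positive scalar curvature iff
$$\Phi^*c_1\cdot\Omega>0\qquad\text{for every }\Phi\in\mathscr G.$$
\end{main}

On $\CP_2\#k\overline{\CP}_2$ this amounts to one linear inequality, which is made explicit in \S\ref{periods}.

Our necessary conditions are those used in LeBrun's work on the Weyl functional \cite{lebweyl}. There, a conformal class is studied by treating its self-dual harmonic form as the symplectic form of an almost-K\"ahler metric. Its curvature is then controlled by \eqref{blair}, and, in the toric case, by the formula of Donaldson and Lejmi \cite{dontor,lejmi} which transfers weighted integrals of the scalar curvature to the boundary of the moment polygon. We use the same link between self-dual and symplectic forms, but aim to construct metrics rather than to estimate them. The boundary of the polygon is the image of an anti-canonical divisor, and the essential point is that such a divisor still controls the scalar curvature when there is no torus action at all.

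\begin{main}\label{anti}
Let $X$ be a compact connected K\"ahler manifold of any dimension. If $X$ has a non-empty smooth anti-canonical divisor, then every K\"ahler class on $X$ contains a K\"ahler metric of positive scalar curvature.
\end{main}

No positivity is assumed of the divisor. For example, the theorem applies to the blow-up of $\CP_2$ at any number of distinct points of a smooth cubic. In the opposite direction, a K\"ahler metric with $s>0$ can only exist on a uniruled manifold; see \cite{tsiamis}.

We begin in \S\ref{harmonic} with the necessary conditions, and with a blow-up construction that leaves the period unchanged. In \S\ref{measure} we reduce the existence of K\"ahler metrics with $s>0$ to an energy inequality. That reduction adapts the work of Berman-Berndtsson \cite{bb} and Chen-Cheng \cite{cc1,cc2}, and we claim no novelty for it. The inequality itself, and so Theorem \ref{anti}, is proved in \S\ref{divisors}. Rational and ruled surfaces are treated in \S\ref{surfaces}, and Theorems \ref{sympl} and \ref{period} are deduced in \S\ref{periods}. Some remaining questions are collected in \S\ref{questions}.

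\section{Self-Dual Harmonic Forms}\label{harmonic}

The restriction on periods mentioned above is the following known fact; see \cite{lebyam} and the proof of \cite[Lemma 3]{lebweyl}.

\begin{prop}\label{sw}
Let $X$ be a rational or ruled complex surface, and let $g$ be any Riemannian metric on $X$ with $s>0$. If $\omega$ is a self-dual harmonic form of $g$ whose class is future-pointing, then $c_1\cdot[\omega]>0$.
\end{prop}

\begin{proof}
Consider the Seiberg-Witten equations of the canonical spin$^c$ structure, perturbed by a self-dual form $\eta$ with harmonic part $\eta_H$. By Taubes \cite{taubes}, the invariant is non-zero in the chamber where $2\pi c_1^+-[\eta_H]$ is past-pointing. If $c_1\cdot[\omega]\le0$, this chamber contains $(g,\epsilon\omega)$ for every $\epsilon>0$, so there is an irreducible solution. But the Weitzenb\"ock formula excludes irreducible solutions when $s>0$ and $\epsilon$ is small.
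\end{proof}

A symplectic blow-up always gives the exceptional sphere positive area. To prove Theorem \ref{period}, we will also need to give it period exactly zero. This can be done by blowing up with respect to a complex structure for which $\omega$ is the real part of a holomorphic form.

\begin{lem}\label{blow}
Let $(N,g,\omega)$ be a compact connected almost-K\"ahler $4$-manifold with $s>0$. Then $N\#m\overline{\CP}_2$ has a metric of positive scalar curvature for which the class $([\omega],0)$ contains a closed self-dual form.
\end{lem}

\begin{proof}
We describe the construction at one point; it is carried out at $m$ distinct points simultaneously. Choose Darboux coordinates in which $g$ agrees at the origin with the Euclidean metric $g_0$. Let $r$ be the Euclidean radius and $J_0$ the standard complex structure. Then $g=g_0(e^{A}\cdot,\cdot)$, where $A=O(r)$ is symmetric and anti-commutes with $J_0$. Fix a cut-off function $\chi$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For small $\delta>0$, replace $A$ by $\chi(r/\delta)A$. The new metric is still compatible with $\omega$, is Euclidean for $r\le\delta$, and has curvature $O(\delta^{-1})$.

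There is a constant orthogonal complex structure $I$, compatible with the orientation, for which $\omega=\mathrm{Re}\,(d\zeta_1\wedge d\zeta_2)$. Blow up the origin with respect to $I$, and on $r\le\delta$ use the $I$-K\"ahler form
$$\tfrac i2\,\partial\bar\partial\left[r^2+\delta^4\bigl(1-\chi(2r/\delta)\bigr)\log(r^2/\delta^2)\right].$$
For $r\le\delta/2$ this is the Burns metric, which is smooth on the blow-up and scalar-flat \cite{leb88}. For $\delta/2\le r\le\delta$ it is uniformly close to $g_0$ and has bounded curvature. The pull-back of $\omega$ is smooth and closed. It is also self-dual everywhere, because the real part of a $(2,0)$-form is self-dual for any Hermitian metric.

Call the resulting metric $g_\delta$. On $N_\delta=\{r\ge\delta/2\}\subset N$ it is uniformly equivalent to $g$. Functions extend from $N_\delta$ to $N$ with uniformly bounded $H^1$-norm, so $\|u\|_{L^4(N_\delta)}\le C\|u\|_{H^1(N_\delta)}$. The annulus $\{\delta/2\le r\le2\delta\}$ has volume $O(\delta^4)$, so the integral of $u^2$ over it is at most $C\delta^2\|u\|^2_{H^1(N_\delta)}$. Hence
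$$\int\left(6|du|^2+su^2\right)d\mu\ \ge\ (c-C\delta)\|u\|^2_{H^1(N_\delta)}+6\int_{r\le\delta/2}|du|^2d\mu,$$
where $c>0$ and $C$ are independent of $\delta$. For small $\delta$ the conformal Laplacian of $g_\delta$ is therefore positive, and $g_\delta$ is conformal to a metric with $s>0$. Self-duality is unaffected by the conformal change.
\end{proof}

\section{The Scalar-Curvature Measure}\label{measure}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, scaled so that $\int\omega^n=1$. Set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and let $\rho\in c_1$ be the Ricci form of $\omega$ divided by $2\pi$. For a K\"ahler potential $\varphi$, write
$$\omega_\varphi=\omega+dd^c\varphi,\qquad\omega_\varphi^n=e^F\omega^n,\qquad\tr_\varphi\theta=\frac{n\,\theta\wedge\omega_\varphi^{n-1}}{\omega_\varphi^n},\qquad\Delta_\varphi=\tr_\varphi dd^c.$$
Then $S_\varphi=\tr_\varphi\rho-\Delta_\varphi F$ is $1/4\pi$ times the scalar curvature of $\omega_\varphi$, and its mean is $\bar S=n\,c_1\cdot[\omega]^{n-1}$. Define
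$$\mathscr H(\varphi)=\int F\,\omega_\varphi^n,\qquad\mathscr E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int\varphi\,\omega_\varphi^j\wedge\omega^{n-j},$$
and, for any closed $(1,1)$-current $\theta$,
$$\mathscr E_\theta(\varphi)=\sum_{j=0}^{n-1}\int\varphi\,\theta\wedge\omega_\varphi^j\wedge\omega^{n-1-j}.$$
We will work with
$$\mathscr N=\mathscr H-\mathscr E_\rho,$$
whose first variation is $-\int\dot\varphi\,S_\varphi\,\omega_\varphi^n$. The Mabuchi energy is $\mathscr M=\mathscr N+\bar S\,\mathscr E$ \cite{chenlow}. We also fix $B>0$ such that $-B\omega\le\rho\le B\omega$.

The following published results will be used.
\begin{enumerate}
\item[(a)] {\em Tian} \cite{tian}. There are $\alpha,C>0$ such that $\int e^{-\alpha u}\omega^n\le C$ for every K\"ahler potential $u$ with $\sup u=0$.
\item[(b)] {\em Ko{\l}odziej} \cite{kol}. If $\sup\varphi=0$, a bound on $\int e^{2F}\omega^n$ gives a bound on $\|\varphi\|_{C^0}$.
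\item[(c)] {\em Chen, Chu-Tosatti-Weinkove, Berman-Berndtsson} \cite{chengeo,ctw,bb}. Two K\"ahler potentials $u_0,u_1$ are joined by a $C^{1,1}$ geodesic $u_t$, which is convex in $t$. Its initial velocity $\dot u$ satisfies
$$\mathscr E(u_1)-\mathscr E(u_0)=\int\dot u\,\omega_{u_0}^n,\qquad\mathscr M(u_1)-\mathscr M(u_0)\ge\int\dot u\,(\bar S-S_{u_0})\,\omega_{u_0}^n.$$
\item[(d)] {\em Chen-Cheng} \cite{cc1,cc2}. If $\sup\varphi=0$, bounds on $\mathscr H(\varphi)$ and $\|S_\varphi\|_{C^0}$ give bounds on $\|\varphi\|_{W^{4,p}}$ and $\|F\|_{W^{2,p}}$ for every $p<\infty$.
\end{enumerate}

\begin{prop}\label{crit}
Suppose that $\bar S>0$, and that there is a constant $A>0$ such that
\begin{equation}\label{coer}
\mathscr H(\varphi)\le A\,\mathscr N(\varphi)+A
\end{equation}
for all K\"ahler potentials with $\sup\varphi=0$. Then $[\omega]$ contains a K\"ahler metric of positive scalar curvature.
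\end{prop}

\begin{proof}
Choose $a_0>0$ with $S_0+a_0>0$, and put $f=(S_0+a_0)/(\bar S+a_0)$. Thus $f>0$ and $\int f\omega^n=1$. For $a\in[0,a_0]$, consider the equation
\begin{equation}\label{path}
(S_\varphi+a)\,\omega_\varphi^n=(\bar S+a)f\,\omega^n,\qquad\sup\varphi=0.
\end{equation}
(Twisting the Mabuchi energy by a fixed measure in this way goes back to \cite{bb}.) When $a=a_0$, the equation is solved by $\varphi=0$, and any solution for $a=0$ has $S_\varphi>0$. We show that the set of $a$ for which a solution exists is open and closed.

{\em Openness.} The two sides of \eqref{path} always have the same integral. At a solution, the linearization of the left side is $\omega_\varphi^n$ times
$$v\longmapsto-\kappa_1\mathcal Lv+\kappa_2\,\mathrm{div}\bigl((S_\varphi+a)\nabla v\bigr),$$
where $\kappa_1,\kappa_2$ are positive constants, and $\mathcal L$ is the real Lichnerowicz operator of $\omega_\varphi$, which is self-adjoint and non-negative. Since $S_\varphi+a>0$, the kernel of this self-adjoint elliptic operator consists of constants. The implicit function theorem therefore applies.

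{\em The entropy bound.} From now on, $\varphi$ solves \eqref{path}, and constants are independent of $a$ and $\varphi$. Apply (c) with $u_0=\varphi$ and $u_1=0$. Convexity in $t$ gives $\dot u\le-\varphi$, so
$$-\mathscr M(\varphi)\ge(\bar S+a)\int\dot u\,(\omega_\varphi^n-f\omega^n)\ge(\bar S+a)\left(-\mathscr E(\varphi)+\int\varphi f\omega^n\right).$$
Now $\mathscr E(\varphi)\le0$, and $\int|\varphi|\,\omega^n\le C$ by (a). Hence
$$\mathscr N(\varphi)\le a\,\mathscr E(\varphi)-(\bar S+a)\int\varphi f\omega^n\le C,$$
and \eqref{coer} gives $\mathscr H(\varphi)\le C$.

{\em The uniform bound.} We cannot yet apply (d), because $S_\varphi$ involves $e^{-F}$. Indeed, \eqref{path} says that
\begin{equation}\label{lap}
\Delta_\varphi F=\tr_\varphi\rho+a-(\bar S+a)fe^{-F}.
\end{equation}
We therefore run the $C^0$ argument of \cite{cc1} with $G=\log(1+e^F)$ in place of $F$. By \eqref{lap},
$$\Delta_\varphi G\ge\frac{e^F}{1+e^F}\,\Delta_\varphi F\ge-B\tr_\varphi\omega-C.$$
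The entropy bound controls $b=\int Ge^F\omega^n$ from above. By Yau's theorem \cite{yau}, there is a potential $\psi$ with $\sup\psi=0$ and $\omega_\psi^n=b^{-1}Ge^F\omega^n$. The inequality of arithmetic and geometric means gives $\tr_\varphi\omega_\psi\ge n(G/b)^{1/n}$. Take $\alpha\le1$ as in (a), and set
$$\lambda=B+2,\qquad v=G+\tfrac\alpha2\psi-\lambda\varphi.$$
Then
$$\Delta_\varphi v\ge\tr_\varphi\omega+c\,G^{1/n}-C.$$
Center a holomorphic coordinate ball $\{|z|\le1\}$ at a maximum point of $v$. We may do this so that $\omega$ is uniformly comparable to the Euclidean form, and $\kappa\,dd^c|z|^2\le\omega$ for a uniform $\kappa>0$. Put $\delta=\alpha/(2n\lambda)$ and $U=\exp\bigl(\delta(v-\kappa|z|^2)\bigr)$. Then
$$\Delta_\varphi U\ge\delta U\,(c\,G^{1/n}-C),$$
and the right side is negative only on a set where $G\le C_1$. The maximum $U(0)$ is at least $e^{\delta\kappa}$ times any boundary value of $U$. Moreover, the real coefficient matrix of $\Delta_\varphi$ has determinant comparable to $e^{-2F}$. The Alexandrov maximum principle \cite[Theorem 9.1]{gt} thus yields
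$$(1-e^{-\delta\kappa})\,U(0)\le C\left(\int_{\{|z|\le1,\ G\le C_1\}}U^{2n}e^{2F}\omega^n\right)^{1/2n}\le C\left(\int_Xe^{-\alpha\varphi}\omega^n\right)^{1/2n}\le C.$$
So $v\le C$ on $X$, whence $F\le G\le C-\frac\alpha2\psi$. By (a), $\int e^{2F}\omega^n\le C$, and (b) now gives $\|\varphi\|_{C^0}\le C$.

{\em Closedness.} At a minimum point of $F+B\varphi$, equation \eqref{lap} gives
$$0\le a_0+nB-\bar S\,fe^{-F}.$$
Since $\bar S>0$, this bounds $F$ below at that point, and therefore everywhere, because $\varphi$ is bounded. By \eqref{path}, $S_\varphi$ is now bounded, so (d) applies. In particular, the metrics $\omega_\varphi$ are uniformly equivalent to $\omega$ and are bounded in $C^{1,\beta}$ for $\beta<1$. Schauder theory, applied alternately to \eqref{lap} and to $\omega_\varphi^n=e^F\omega^n$, bounds all derivatives of $\varphi$. This proves closedness.
\end{proof}

We will also need the following elementary perturbation result.

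\begin{lem}\label{perturb}
If a K\"ahler metric on $X$ has $s\ge0$ and $s\not\equiv0$, then its class contains a K\"ahler metric with $s>0$.
\end{lem}

\begin{proof}
Let $Z$ be the zero set of $s$. Since $ds=0$ along $Z$, the first variation of $s$ in the direction of a potential $v$ is a positive multiple of $-\mathcal Lv$ at the points of $Z$. The kernel of $\mathcal L$ is finite-dimensional, and consists of functions with holomorphic gradient, so none of its non-zero elements vanishes on an open set. We can thus modify the constant function $1$, on a ball whose closure misses $Z$, to obtain a function $q$ orthogonal to $\ker\mathcal L$. Solve $-\mathcal Lv=q$. The first variation of $s$ is then bounded below by a positive constant on a neighborhood of $Z$, and so is $s$ itself outside this neighborhood. Hence $\omega+t\,dd^cv$ has $s>0$ for small $t>0$.
\end{proof}

\section{Anti-Canonical Divisors}\label{divisors}

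We keep the notation of \S\ref{measure}, and now assume that $X$ has a non-empty smooth anti-canonical divisor $D$, with components $D_i$. In particular, $\bar S=n\int_D\omega^{n-1}>0$. Let $\sigma$ be a section of $K^{-1}$ which defines $D$. Measure its length with the metric induced by $\omega^n$, and scale it so that $|\sigma|\le1$. The function
$$t=-\log|\sigma|^2\ge0$$
satisfies $dd^ct=\rho-[D]$ by the Poincar\'e-Lelong formula. Integration by parts gives $\int t\,(\omega_\varphi^n-\omega^n)=\mathscr E_\rho(\varphi)-\mathscr E_{[D]}(\varphi)$, and hence
\begin{equation}\label{transfer}
\mathscr N(\varphi)=\int(F-t)\,\omega_\varphi^n-\mathscr E_{[D]}(\varphi)+\int t\,\omega^n.
\end{equation}
This is analogous to the toric boundary formula \cite{dontor,lejmi,lebweyl}. It replaces the Ricci form, whose sign we do not know, with an integral over $D$. The price is that the entropy is now measured against the infinite measure $e^t\omega^n$. For the algebraic counterpart of this identity on log Calabi-Yau pairs, see \cite{odakasun}.

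For a K\"ahler potential with $\sup_X\varphi=0$, set
$$m(\varphi)=\max_i\Bigl(-\sup_{D_i}\varphi\Bigr)\ge0,\qquad\beta=n\min_i\int_{D_i}\omega^{n-1}>0.$$
Then $-\mathscr E_{[D]}(\varphi)\ge\beta\,m(\varphi)$, and so
\begin{equation}\label{lower}
\mathscr N(\varphi)\ge\int(F-t)\,\omega_\varphi^n+\beta\,m(\varphi).
\end{equation}
The next lemma will show that the second term pays for any negativity of the first. It is a quantitative form of inversion of adjunction; compare \cite{demkol}. The important point is that the exponent $\alpha$ does not depend on $\delta$.

\begin{lem}\label{adj}
There is an $\alpha\in(0,\beta]$ with the following property. For each $\delta\in(0,1)$ there is a constant $C_\delta$ such that
$$\int_Xe^{-\alpha\varphi+(1-\delta)t}\,\omega^n\le C_\delta\,e^{\alpha\,m(\varphi)}$$
for all K\"ahler potentials with $\sup_X\varphi=0$.
\end{lem}

\begin{proof}
Write $m=m(\varphi)$. By (a), applied to $X$ and to each $D_i$, we can choose $\alpha\in(0,\beta]$ so that
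\begin{equation}\label{alphas}
\int_Xe^{-\alpha\varphi}\omega^n\le C,\qquad\int_De^{-\alpha\varphi}\omega^{n-1}\le Ce^{\alpha m}.
\end{equation}
Cover $D$ by finitely many polydiscs $U'$, each relatively compact in a concentric coordinate polydisc $U=\{|z_j|<e^{-1}\}$. We may assume that, near $\overline U$, the divisor is given by $z_1=0$ and $\omega=dd^cp$ for a smooth function $p$. Away from the sets $U'$, the function $t$ is bounded, and the first inequality of \eqref{alphas} suffices. It therefore remains to estimate $\int_{U'}e^{-\alpha\varphi}|z_1|^{-2(1-\delta)}$, taken with respect to Lebesgue measure.

The Ohsawa-Takegoshi-Manivel theorem \cite{ot,dem} says that, for any plurisubharmonic function $u$ on $U$, the constant function $1$ on $\{z_1=0\}$ has a holomorphic extension $\Psi$ with
$$\int_U\frac{|\Psi|^2e^{-u}}{|z_1|^2\log^2|z_1|}\le C\int_{U\cap\{z_1=0\}}e^{-u},$$
where $C$ is independent of $u$. Taking $u=\alpha(\varphi+p)$ and using \eqref{alphas}, we obtain
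\begin{equation}\label{ext}
\int_U|\Psi|^2e^{-\alpha\varphi}|z_1|^{-2(1-\delta)}\le C_\delta e^{\alpha m}.
\end{equation}
Since $\varphi\le0$, this also bounds $\int_U|\Psi|^2$. The Cauchy estimates then give $|d\Psi|\le C_\delta e^{\alpha m/2}$ on $U'$. Hence $|\Psi|\ge\frac12$ on the part of $U'$ where $|z_1|\le r:=c_\delta e^{-\alpha m/2}$, for a suitable $c_\delta\in(0,1)$. On this part, the desired estimate follows from \eqref{ext}. On the rest of $U'$, we have $|z_1|^{-2(1-\delta)}\le r^{-2}=c_\delta^{-2}e^{\alpha m}$, and it follows from the first inequality of \eqref{alphas}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anti}]
It suffices to verify \eqref{coer}. As in Berman's thermodynamic approach \cite{berman}, we use Jensen's inequality in the form
$$\int(u-F)\,\omega_\varphi^n\le\log\int e^u\omega^n.$$
Let $\sup\varphi=0$, and put $I=\int(-\varphi)\,\omega_\varphi^n$ and $T=\int t\,\omega_\varphi^n$. Taking $u=t/2$, whose exponential is integrable, gives $T\le2\mathscr H+C$. Taking $u=-\alpha\varphi+(1-\delta)t$ and using Lemma \ref{adj} gives
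$$\int(F-t)\,\omega_\varphi^n\ge\alpha I-\delta T-\alpha\,m(\varphi)-C_\delta.$$
Since $\alpha\le\beta$, it now follows from \eqref{lower} that
\begin{equation}\label{almost}
\alpha I\le\mathscr N+2\delta\mathscr H+C_\delta.
\end{equation}
On the other hand, integration by parts shows that $\int(-\varphi)\,\omega_\varphi^j\wedge\omega^{n-j}$ is non-decreasing in $j$. Because $\rho\ge-B\omega$ and $\varphi\le0$, we deduce that $\mathscr E_\rho\le nBI$. Together with \eqref{almost}, this gives
$$\mathscr H=\mathscr N+\mathscr E_\rho\le\mathscr N+\frac{nB}{\alpha}\left(\mathscr N+2\delta\mathscr H+C_\delta\right).$$
Fix $\delta<\min\bigl(1,\alpha/(4nB)\bigr)$. The last occurrence of $\mathscr H$ can then be absorbed on the left, and \eqref{coer} follows. Proposition \ref{crit} completes the proof.
\end{proof}

\section{Model Surfaces and Their K\"ahler Classes}\label{surfaces}

Every rational or ruled surface is deformation equivalent to one of the following, which we will call {\em model surfaces}:
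\begin{itemize}
\item $\CP_1\times\CP_1$;
\item the blow-up of $\CP_2$ at $k\ge0$ points of a smooth cubic which are linearly independent over $\ZZ$ in its group law, the origin being a flex;
\item the blow-up of a $\CP_1$-bundle over a curve of genus $\gamma\ge1$ at $k\ge0$ points lying in distinct fibers.
\end{itemize}
The use of points on a cubic to control the negative curves is classical; see \cite{fm}. By a {\em $(-1)$-curve} we mean a smooth rational curve of self-intersection $-1$.

\begin{defn}
A class $\Omega\in H^2(X,\RR)$ on a model surface is {\em admissible} if it is time-like and future-pointing, $c_1\cdot\Omega>0$, and $\Omega\cdot\sE\ge0$ for every $(-1)$-curve $\sE$.
\end{defn}

Since $\Omega^\perp$ is negative definite, the $(-1)$-curves on which an admissible class vanishes are mutually disjoint, and so finite in number. Contract them to obtain a surface $X'$. Then $\Omega$ is the pull-back of a class $\Omega'$ on $X'$ which satisfies $(\Omega')^2>0$ and $c_1\cdot\Omega'=c_1\cdot\Omega>0$.

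\begin{prop}\label{realize}
If $\Omega$ is admissible, then some orientation-preserving diffeomorphism identifies $(X',\Omega')$ with a K\"ahler surface of positive scalar curvature and its K\"ahler class.
\end{prop}

\begin{proof}[Proof in the rational case]
For $\CP_1\times\CP_1$, every future-pointing time-like class is represented by a product of round metrics. So suppose that $X$ is a blow-up of $\CP_2$. Let $\sH$ be the line class, and let $\sE_j$ be the exceptional curve over the point $p_j$. The proper transform $D$ of the cubic is a smooth anti-canonical curve.

Let $\Gamma\ne D$ be an irreducible curve, of class $d\sH-\sum m_j\sE_j$. If $\Gamma\cdot D=0$, then $\mathcal O(\Gamma)$ is trivial on $D$. This forces $\sum m_jp_j=0$ in the group law, so that all the $m_j$ vanish, and then $d=0$, which is absurd. Hence $c_1\cdot\Gamma\ge1$. By the adjunction formula, either $\Gamma$ is a $(-1)$-curve or $\Gamma^2\ge0$. In the second case, $\Gamma$ is a non-zero element of the closed future cone, and so $\Omega\cdot\Gamma>0$. Also, $\Omega\cdot D=c_1\cdot\Omega>0$.

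Thus $\Omega'$ has positive square, and is positive on every curve in the projective surface $X'$. It has type $(1,1)$ because $p_g=0$, so it is a K\"ahler class by the Nakai-Moishezon criterion for real classes \cite{buchdahl,lamari}. Finally, $D$ meets each contracted curve transversely in one point, so its image is a smooth anti-canonical curve in $X'$. Theorem \ref{anti} now applies.
\end{proof}

An irrational ruled surface need not have any anti-canonical curve, so here we use LeBrun's hyperbolic ansatz \cite{lebcp2,lebruled} instead. That construction imposes an integrality condition on the areas of the exceptional curves. We remove this condition by working equivariantly on a double cover; compare \cite{klp}. Recall that there are exactly two smooth types of oriented $S^2$-bundle over a compact oriented surface, distinguished by $w_2$.

\begin{lem}\label{ansatz}
Let $\gamma\ge1$, $c>0$, and $e_1,\dots,e_k\in(0,4\pi)$ be given. Then there is a $\CP_1$-bundle of either prescribed smooth type over a curve of genus $\gamma$, and a blow-up of it at $k$ points in distinct fibers, which carries a K\"ahler metric with $s\ge0$ and
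$$[\omega]\cdot\sF=4\pi,\qquad[\omega]\cdot\sE_j=e_j,\qquad c_1\cdot[\omega]=c.$$
Here $\sF$ is the fiber class, and the $\sE_j$ are the exceptional curves.
\end{lem}

\begin{proof}
{\em The base.} Let $(\Sigma,g_0)$ be a closed oriented surface of genus $\gamma$ and constant curvature $K_0\le0$. Choose distinct points $x_1,\dots,x_k$, and a smooth function $q\ge0$ which vanishes near them and has integral $c/2$. In this proof, $\Delta=\mathrm{div}\,\mathrm{grad}$. Since $\int(K_0-q)\,dA_0<0$, the equation $\Delta_0\phi=e^{2\phi}+K_0-q$ has a solution \cite{kw}. The metric $g_\Sigma=e^{2\phi}g_0$ has Gauss curvature $K=-1+qe^{-2\phi}$. Thus $K\ge-1$, with equality near the $x_j$, and $\int(K+1)\,dA=c/2$.

Pull $g_\Sigma$ back to a connected double cover $\tilde\Sigma$. The deck transformation $\iota$ defines a free involution $\hat\iota(x,z)=(\iota x,-z)$ of $N=\tilde\Sigma\times[-1,1]$. Choose a lift $\tilde x_j$ of each $x_j$, define $z_j\in(-1,1)$ by $e_j=2\pi(1-z_j)$, and let $Z\subset N$ consist of the points $(\tilde x_j,z_j)$ and their images under $\hat\iota$.

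{\em The potential.} Put $P=1-z^2$, and give the interior of $N$ the metric
$$h=P^{-1}g_\Sigma+P^{-2}dz^2.$$
If $z=\tanh r$, then $h=dr^2+\cosh^2r\,g_\Sigma$, so $h$ is hyperbolic near $Z$. Direct calculation gives
$$\Delta_h(Pu)=P^2\left(\Delta_\Sigma u+Pu_{zz}-4zu_z-2u\right).$$
The expression in parentheses is $(\Delta-2)u$ on $\tilde\Sigma\times S^4$, if $z$ is regarded as the height function of the unit $4$-sphere. Each point of $Z$ corresponds to a $3$-sphere in this product. Apply $(2-\Delta)^{-1}$ to suitable positive multiples of the uniform measures on these spheres. The result is $SO(4)$-invariant, and so defines an $\hat\iota$-invariant function $u\ge0$ on $N-Z$, smooth up to the boundary, such that $V=1+Pu$ satisfies
$$\Delta_hV=-2\pi\sum_{p\in Z}\delta_p.$$
The $2$-form $\Theta=*_hdV$ is closed on $N-Z$, has flux $-2\pi$ at each point of $Z$, and satisfies $\hat\iota^*\Theta=-\Theta$. In isothermal coordinates on $\tilde\Sigma$,
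$$\Theta=u_x\,dy\wedge dz+u_y\,dz\wedge dx+V_z\,dA,$$
so $\Theta$ is smooth up to the boundary.

{\em The circle bundle.} Let $Q=(N-Z)/\hat\iota$, and let $\tilde\ZZ$ be the local system defined by the double cover. The space $N/\hat\iota$ retracts onto $\Sigma$, and $H^2(\Sigma,\tilde\ZZ)=\ZZ_2$. There is therefore an exact sequence
$$0\to\ZZ_2\to H^2(Q,\tilde\ZZ)\to\ZZ^k\to0,$$
in which the map to $\ZZ^k$ records the fluxes. The twisted de Rham class of $\Theta/2\pi$ thus has exactly two integral lifts. Each lift is the twisted Euler class of a circle bundle over $Q$ with structure group $O(2)$, and this bundle has a connection with curvature $\Theta$. Pulling back, we get a principal circle bundle over $N-Z$, a connection form $\theta$ with $d\theta=\Theta$, and a lift of $\hat\iota$ to an involution which sends $\theta$ to $-\theta$.

{\em The metric.} Over the interior of $N-Z$, set
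$$g=Vg_\Sigma+\frac VP\,dz^2+\frac PV\,\theta^2,\qquad\omega=V\,dA+dz\wedge\theta.$$
This is an instance of LeBrun's ansatz \cite[Proposition 1]{lebcp2} for K\"ahler metrics with a circle action. Its scalar curvature is
$$s=\frac{2K-P''}{V}=\frac{2(K+1)}{V}\ge0.$$
Near $Z$, the metric $h$ is hyperbolic and $V$ is a Green's function plus a harmonic function. The K\"ahler structure therefore extends smoothly when one point is added over each point of $Z$, exactly as in \cite{lebcp2,lebruled}. It also extends smoothly when the circles over $z=\pm1$ are collapsed. Indeed, $V=1+Pu$ with $u$ smooth, while $P^{-1}dz^2+P\,d\vartheta^2$ is the round metric on $S^2$ and $P\,d\vartheta$ is a smooth $1$-form there.

The involution is free and preserves both $g$ and $\omega$. The quotient is a compact K\"ahler surface with a holomorphic map to $\Sigma$. The fiber over any point other than the $x_j$ is a sphere of area $4\pi$. The fiber over $x_j$ has two components, of areas $2\pi(1\mp z_j)$, and these are consequently $(-1)$-curves. Let $\sE_j$ be the one given by $z\ge z_j$ over $\tilde x_j$, so that it has area $e_j$. Contracting the $\sE_j$ produces a $\CP_1$-bundle over $\Sigma$. Moreover,
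$$c_1\cdot[\omega]=\frac1{4\pi}\int s\,d\mu=2\int_\Sigma(K+1)\,dA=c.$$

It remains to compare the two integral lifts. They differ by the generator of $H^2(\Sigma,\tilde\ZZ)$, which can be supported in a small disc missing the $x_j$. Changing the lift therefore reglues the part of the bundle over this disc by a loop of degree one in $SO(2)$. This loop is essential in $SO(3)$, so the regluing changes the smooth type of the $\CP_1$-bundle. Hence both types occur.
\end{proof}

\begin{proof}[Proof of Proposition \ref{realize} in the irrational case]
The $(-1)$-curves of $X$ are the components of its reducible fibers, so $X'$ is again a model surface. Since $\sF$ is a non-zero element of the closed future cone, we may rescale so that $\Omega'\cdot\sF=4\pi$. The numbers $e_j=\Omega'\cdot\sE_j$ associated with $X'$ then lie in $(0,4\pi)$. Apply Lemma \ref{ansatz} to these numbers and to $c=c_1\cdot\Omega'$, using the smooth type of the bundle of which $X'$ is a blow-up. By Lemma \ref{perturb}, the resulting K\"ahler class contains a metric with $s>0$.

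There is an orientation-preserving diffeomorphism from $X'$ to this surface which preserves the classes $\sF$ and $\sE_j$. It preserves $c_1$, because $c_1$ is determined by the conditions $c_1\cdot\sF=2$, $c_1\cdot\sE_j=1$, and $c_1^2=2\chi+3\tau$. As $\sF$, the $\sE_j$, and $c_1$ form a basis of $H^2(X',\RR)$, it also identifies $\Omega'$ with the K\"ahler class.
\end{proof}

\section{Symplectic Forms and Periods}\label{periods}

We will use two results from the classification of symplectic structures on rational and ruled surfaces \cite{lalmcd,liliu1,liliu2,mcduff}; see \cite{salamon} for a survey. Let $(M,\omega)$ be a symplectic $4$-manifold which is diffeomorphic to such a surface.
\begin{enumerate}
\item[(e)] There is an orientation-preserving diffeomorphism from $M$ to a model surface $X$ which takes $c_1(M,\omega)$ to $c_1(X)$, and takes $[\omega]$ to a future-pointing class that is positive on every $(-1)$-curve.
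\item[(f)] Any symplectic form on $M$ which is cohomologous to $\omega$ is the pull-back of $\omega$ by a diffeomorphism.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{sympl}]
Clearly (iii) implies (ii), and (ii) implies (i) by \eqref{blair}. Assume (i). By the theorem of Liu and Ohta-Ono, $M$ is rational or ruled. By (e), we may identify it with a model surface in such a way that $[\omega]$ is admissible and vanishes on no $(-1)$-curve. Proposition \ref{realize} then provides a K\"ahler structure on $M$ with $s>0$ whose K\"ahler form is cohomologous to $\omega$. By (f), some diffeomorphism carries this form to $\omega$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{period}]
Deformations preserve $c_1$ and the future cone, so we may take $M$ to be a model surface $X$. If $\Omega$ spans the period of a metric with $s>0$, the stated inequalities follow by applying Proposition \ref{sw} to the pull-backs of this metric by elements of $\mathscr G$.

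Conversely, assume these inequalities, and fix a K\"ahler class $\Omega_0$. The group $\mathscr G$ acts on $H^2$ by integral isometries, so the orbit of $\Omega$ is a closed discrete subset of a hyperboloid. After moving $\Omega$ by an element of $\mathscr G$, we may therefore assume that $\Omega\cdot\Omega_0$ is minimal on this orbit. For any $(-1)$-curve $\sE$, the reflection
$$\Omega\longmapsto\Omega+2(\Omega\cdot\sE)\sE$$
is induced by an element of $\mathscr G$, obtained from complex conjugation of the corresponding $\overline{\CP}_2$ summand. Since $\sE\cdot\Omega_0>0$, minimality implies that $\Omega\cdot\sE\ge0$. By hypothesis, $c_1\cdot\Omega>0$, so $\Omega$ is admissible.

Proposition \ref{realize} now gives a K\"ahler metric with $s>0$ on the smooth manifold $X'$, with K\"ahler class $\Omega'$. But $X=X'\#m\overline{\CP}_2$ and $\Omega=(\Omega',0)$, so Lemma \ref{blow} supplies the required metric.
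\end{proof}

On $\CP_2\#k\overline{\CP}_2$, with $k\ge3$, call a time-like class $a\sH-\sum e_j\sE_j$ {\em reduced} if
$$e_1\ge\dots\ge e_k\ge0\qquad\text{and}\qquad a\ge e_1+e_2+e_3.$$
Every future-pointing time-like class is $\mathscr G$-equivalent to a reduced one. To see this, minimize $a$ over its orbit, and recall that permutations of the $\sE_j$, changes of their signs, and reflection in $\sH-\sE_1-\sE_2-\sE_3$ are all induced by diffeomorphisms \cite{wall}.

\begin{cor}
A reduced class on $\CP_2\#k\overline{\CP}_2$ spans the period of a metric of positive scalar curvature iff
$$e_1+\dots+e_k<3a.$$
Every time-like line is such a period if $k\le9$, but this fails for every $k\ge10$.
\end{cor}

\begin{proof}
The inequality says that $c_1\cdot\Omega>0$, so it is necessary. For the converse, note that a reduced class is a non-negative combination of $\sH$, $\sH-\sE_1$, $2\sH-\sE_1-\sE_2$, and the classes
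$$3\sH-\sE_1-\dots-\sE_j=D+\sE_{j+1}+\dots+\sE_k,\qquad j\ge3.$$
On a model surface, the first three are nef. The others are non-negative on each $(-1)$-curve $\sE$, since $D\cdot\sE=1$ and $\sE_i\cdot\sE\ge0$ unless $\sE=\sE_i$. A reduced class with $c_1\cdot\Omega>0$ is therefore admissible, and the preceding proof applies.

If $k\le9$, then $c_1$ is a non-zero element of the closed future cone, and the condition of Theorem \ref{period} always holds. If $k\ge10$, take $a=3$ and $e_1=\dots=e_{10}=9/10$, with the other $e_j$ equal to zero. This class is reduced and violates the inequality.
\end{proof}

\section{Further Questions}\label{questions}

It is natural to ask what happens on the wall $c_1\cdot[\omega]=0$ itself. When $\gamma\ge2$, the proof of Lemma \ref{ansatz} also works with $q\equiv0$ and $c=0$, and it then produces scalar-flat metrics. In view of (e) and (f), every symplectic form with $c_1\cdot[\omega]=0$ on a ruled surface over a curve of genus at least two is therefore the K\"ahler form of a scalar-flat K\"ahler metric. We do not know whether the same is true of rational surfaces. The method of \S\ref{divisors} cannot decide this, since a curve in the class $c_1$ would have zero area.

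In Theorem \ref{sympl} we are free to choose the complex structure, and in the rational case we chose one with a smooth anti-canonical curve. For a very general blow-up of $\CP_2$ at ten or more points there is no such curve. Does every K\"ahler class with $c_1\cdot[\omega]>0$ on such a surface nonetheless contain a metric with $s>0$?

Finally, one would like to allow the divisor in Theorem \ref{anti} to have normal crossings, as it does in the toric case. The identity \eqref{transfer} remains valid, so what is needed is an analog of Lemma \ref{adj} which accounts for the deeper strata of $D$.

\begin{thebibliography}{99}

\bibitem{berman} {\sc R.~J. Berman}, {\em A thermodynamical formalism for Monge-Amp\`ere equations, Moser-Trudinger inequalities and K\"ahler-Einstein metrics}, Adv. Math., 248 (2013), pp.~1254--1297.

\bibitem{bb} {\sc R.~J. Berman and B.~Berndtsson}, {\em Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc., 30 (2017), pp.~1165--1196.

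\bibitem{blair} {\sc D.~E. Blair}, {\em The ``total scalar curvature'' as a symplectic invariant and related results}, in Proc. 3rd Congress of Geometry (Thessaloniki, 1991), 1992, pp.~79--83.

\bibitem{brown} {\sc G.~Brown}, {\em The sign of scalar curvature on K\"ahler blowups}, e-print, 2024.

\bibitem{buchdahl} {\sc N.~Buchdahl}, {\em On compact K\"ahler surfaces}, Ann. Inst. Fourier, 49 (1999), pp.~287--302.

\bibitem{chenlow} {\sc X.~X. Chen}, {\em On the lower bound of the Mabuchi energy and its application}, Internat. Math. Res. Notices, (2000), pp.~607--623.

\bibitem{chengeo} {\sc X.~X. Chen}, {\em The space of K\"ahler metrics}, J. Differential Geom., 56 (2000), pp.~189--234.

\bibitem{cc1} {\sc X.~X. Chen and J.~Cheng}, {\em On the constant scalar curvature K\"ahler metrics (I): A priori estimates}, J. Amer. Math. Soc., 34 (2021), pp.~909--936.

\bibitem{cc2} {\sc X.~X. Chen and J.~Cheng}, {\em On the constant scalar curvature K\"ahler metrics (II): Existence results}, J. Amer. Math. Soc., 34 (2021), pp.~937--1009.

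\bibitem{ctw} {\sc J.~Chu, V.~Tosatti, and B.~Weinkove}, {\em On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE, 3 (2017), Paper No.~15.

\bibitem{dem} {\sc J.-P. Demailly}, {\em On the Ohsawa-Takegoshi-Manivel $L^2$ extension theorem}, in Complex Analysis and Geometry, vol.~188 of Progr. Math., Birkh\"auser, 2000, pp.~47--82.

\bibitem{demkol} {\sc J.-P. Demailly and J.~Koll\'ar}, {\em Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup., 34 (2001), pp.~525--556.

\bibitem{dontor} {\sc S.~K. Donaldson}, {\em Scalar curvature and stability of toric varieties}, J. Differential Geom., 62 (2002), pp.~289--349.

\bibitem{fm} {\sc R.~Friedman and J.~W. Morgan}, {\em On the diffeomorphism types of certain algebraic surfaces. I}, J. Differential Geom., 27 (1988), pp.~297--369.

\bibitem{gt} {\sc D.~Gilbarg and N.~S. Trudinger}, {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

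\bibitem{hitchin} {\sc N.~J. Hitchin}, {\em On the curvature of rational surfaces}, in vol.~27, part 2, of Proc. Sympos. Pure Math., Amer. Math. Soc., 1975, pp.~65--80.

\bibitem{katz} {\sc M.~Katz}, {\em Four-manifold systoles and surjectivity of period map}, Comment. Math. Helv., 78 (2003), pp.~772--786.

\bibitem{kw} {\sc J.~L. Kazdan and F.~W. Warner}, {\em Curvature functions for compact $2$-manifolds}, Ann. of Math., 99 (1974), pp.~14--47.

\bibitem{klp} {\sc J.~Kim, C.~LeBrun, and M.~Pontecorvo}, {\em Scalar-flat K\"ahler surfaces of all genera}, J. Reine Angew. Math., 486 (1997), pp.~69--95.

\bibitem{kol} {\sc S.~Ko{\l}odziej}, {\em The complex Monge-Amp\`ere equation}, Acta Math., 180 (1998), pp.~69--117.

\bibitem{lalmcd} {\sc F.~Lalonde and D.~McDuff}, {\em $J$-curves and the classification of rational and ruled symplectic $4$-manifolds}, in Contact and Symplectic Geometry, Cambridge Univ. Press, 1996, pp.~3--42.

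\bibitem{lamari} {\sc A.~Lamari}, {\em Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl., 78 (1999), pp.~249--263.

\bibitem{leb88} {\sc C.~LeBrun}, {\em Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys., 118 (1988), pp.~591--596.

\bibitem{lebcp2} {\sc C.~LeBrun}, {\em Explicit self-dual metrics on $\CP_2\#\cdots\#\CP_2$}, J. Differential Geom., 34 (1991), pp.~223--253.

\bibitem{lebruled} {\sc C.~LeBrun}, {\em Scalar-flat K\"ahler metrics on blown-up ruled surfaces}, J. Reine Angew. Math., 420 (1991), pp.~161--177.

\bibitem{lebyam} {\sc C.~LeBrun}, {\em Yamabe constants and the perturbed Seiberg-Witten equations}, Comm. Anal. Geom., 5 (1997), pp.~535--553.

\bibitem{lebweyl} {\sc C.~LeBrun}, {\em Weyl curvature, del Pezzo surfaces, and almost-K\"ahler geometry}, J. Geom. Anal., 25 (2015), pp.~1744--1772.

\bibitem{lejmi} {\sc M.~Lejmi}, {\em Extremal almost-K\"ahler metrics}, Internat. J. Math., 21 (2010), pp.~1639--1662.

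\bibitem{liliu1} {\sc T.-J. Li and A.-K. Liu}, {\em Symplectic structure on ruled surfaces and a generalized adjunction formula}, Math. Res. Lett., 2 (1995), pp.~453--471.

\bibitem{liliu2} {\sc T.-J. Li and A.-K. Liu}, {\em Uniqueness of symplectic canonical class, surface cone and symplectic cone of $4$-manifolds with $b^+=1$}, J. Differential Geom., 58 (2001), pp.~331--370.

\bibitem{liu} {\sc A.-K. Liu}, {\em Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett., 3 (1996), pp.~569--585.

\bibitem{mcduff} {\sc D.~McDuff}, {\em From symplectic deformation to isotopy}, in Topics in Symplectic $4$-Manifolds, Int. Press, 1998, pp.~85--99.

\bibitem{odakasun} {\sc Y.~Odaka and S.~Sun}, {\em Testing log K-stability by blowing up formalism}, Ann. Fac. Sci. Toulouse Math., 24 (2015), pp.~505--522.

\bibitem{ot} {\sc T.~Ohsawa and K.~Takegoshi}, {\em On the extension of $L^2$ holomorphic functions}, Math. Z., 195 (1987), pp.~197--204.

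\bibitem{ohtaono} {\sc H.~Ohta and K.~Ono}, {\em Notes on symplectic $4$-manifolds with $b_2^+=1$, II}, Internat. J. Math., 7 (1996), pp.~755--770.

\bibitem{rollinsinger} {\sc Y.~Rollin and M.~Singer}, {\em Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math., 162 (2005), pp.~235--270.

\bibitem{salamon} {\sc D.~Salamon}, {\em Uniqueness of symplectic structures}, Acta Math. Vietnam., 38 (2013), pp.~123--144.

\bibitem{scaduto} {\sc C.~Scaduto}, {\em Metric stretching and the period map for smooth $4$-manifolds}, e-print, 2023.

\bibitem{shawang} {\sc Z.~Sha and J.~Wang}, {\em Scalar curvature on K\"ahler blow-ups and systolic inequalities}, e-print arXiv:2608.27433, 2026.

\bibitem{taubes} {\sc C.~H. Taubes}, {\em The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett., 1 (1994), pp.~809--822.

\bibitem{tian} {\sc G.~Tian}, {\em On K\"ahler-Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$}, Invent. Math., 89 (1987), pp.~225--246.

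\bibitem{tsiamis} {\sc R.~Tsiamis}, {\em Sharp systolic inequalities for K\"ahler manifolds}, e-print arXiv:2605.20178, 2026.

\bibitem{wall} {\sc C.~T.~C. Wall}, {\em Diffeomorphisms of $4$-manifolds}, J. London Math. Soc., 39 (1964), pp.~131--140.

\bibitem{yau} {\sc S.-T. Yau}, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation. I}, Comm. Pure Appl. Math., 31 (1978), pp.~339--411.

\end{thebibliography}
\end{document}
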